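# Vortex lines must turn through a right angle at a Navier–Stokes singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a suitable weak solution of the three-dimensional Navier–Stokes equations is regular if short arcs of vortex lines, in the region of high vorticity, turn by at most a fixed angle less than $\pi/2$. Different vortex lines are never compared, and no blow-up rate is assumed. In particular, the Constantin–Fefferman criterion holds with an arbitrary modulus of continuity. This removes both the Hölder exponent $1/2$ of Beirão da Veiga and Berselli and the Type I hypothesis of Giga and Miura. Bounded curvature of the intense vortex lines also suffices. We further show that if intense vortex lines do not fold back on themselves, then the solution obeys scale-invariant bounds. This is a rigorous form of a scenario proposed by Grujić for closing the scaling gap.

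## 1. Introduction

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t)$, and let $Q_r=Q_r(0,0)$. We consider suitable weak solutions of

$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0\qquad\text{in }Q_1 .$$

Thus $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $p\in L^{3/2}$, and the local energy inequality holds. The force is smooth on $\overline{Q_1}$. We absorb its gradient part into $p$, so that $\operatorname{div}f=0$. Our results are new for $f=0$. We allow a force so that they also apply to the singular solutions constructed by OpenAI (see [LR]).

A point $z\in B_1\times(-1,0]$ is *regular* if $u$ is bounded in some $Q_r(z)$, and *singular* otherwise. Write $\omega=\operatorname{curl}u$ and $\xi=\omega/|\omega|$. Pointwise hypotheses are imposed only at regular points with $t<0$.

### Previous results

Constantin and Fefferman [CF] proved regularity when

$$|\xi(x,t)\times\xi(y,t)|\le C|x-y|^\beta\quad\text{whenever } |\omega(x,t)|,\ |\omega(y,t)|>M, \tag{1.1}$$

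with $\beta=1$. Beirão da Veiga and Berselli [BB] reached $\beta=1/2$, and this was localized in [G09]. The case $\beta<1/2$ has remained open; see [BdV] and the recent account in [G26b].

Giga and Miura [GM] allow any modulus of continuity, but they assume the Type I bound $\|u(t)\|_\infty\le C|t|^{-1/2}$. The mean-oscillation criterion of [G26a] also assumes a scale-invariant bound. Berselli [Be] allows sufficiently small jumps of $\xi$.

The closest work is that of Lei, Ren and Tian [LRT]. They prove regularity if, on $\{|\omega|>M\}$, the direction $\xi$ lies in a double cone that is fixed in space and time. They also prove regularity if $|\xi(x,t)\times\xi(y,t)|\le\kappa<1$ for all pairs of points with *nonzero* vorticity. They point out that this does not fully improve [CF, BB], because they cannot restrict the second hypothesis to $\{|\omega|>M\}$.

In another direction, Grujić [G13] proved that one-dimensional sparseness of the intense vorticity, at a small multiple of the scale $\|\omega\|_\infty^{-1/2}$, prevents blow-up. He argued heuristically that macroscopically long vortex filaments would produce this scale, and so close the scaling gap for large data.

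### New results

A *vortex arc* at time $t$ is a curve $\gamma:[0,L]\to B_1$, consisting of regular points where $\omega\neq0$, with $\gamma'=\xi(\gamma,t)$. It is *$M$-intense* if $|\omega|>M$ along it. Below, $M\ge1$, $\delta>0$ and $0<c\le 1$ are arbitrary constants.

**Theorem 1.** *Suppose that every $M$-intense vortex arc of length $L\le\delta$ satisfies*

$$\gamma'(0)\cdot\gamma'(L)\ge c. \tag{A}$$

*Then every point of $B_1\times(-1,0]$ is regular.*

Applying this in shrinking cylinders gives a description of every singular point. Arbitrarily near it there are arbitrarily short and arbitrarily intense vortex arcs that turn through angles arbitrarily close to $\pi/2$.

**Corollary 2.** *Each of the following conditions implies regularity in $B_1\times(-1,0]$.*

1. *There is $\kappa<1$ such that $|\xi(x,t)\times\xi(y,t)|\le\kappa$ whenever $|x-y|\le\delta$ and $|\omega(x,t)|,|\omega(y,t)|>M$. In particular, (1.1) suffices with any $\beta>0$, or with any modulus of continuity.*
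2. *The curvature $|(\xi\cdot\nabla)\xi|$ of the vortex lines is bounded on $\{|\omega|>M\}$.*

*Proof.* In case 1, along a short intense arc the continuous function $\gamma'(0)\cdot\gamma'(s)$ starts at $1$ and has modulus at least $\sqrt{1-\kappa^2}$. So (A) holds. In case 2, (A) holds with $c=1/2$ for small $\delta$. ∎

The axis in the double cone theorem of [LRT] can also be allowed to move arbitrarily.

**Theorem 3.** *Suppose that for each $t$ there is a unit vector $e(t)$ such that $|\xi(x,t)\cdot e(t)|\ge c$ whenever $|\omega(x,t)|>M$. Then every point of $B_1\times(-1,0]$ is regular.*

Integrating along an arc shows that the hypotheses of Theorems 1 and 3 each imply the chord-arc condition

$$|\gamma(L)-\gamma(0)|\ge cL\quad\text{for every $M$-intense vortex arc of length }L\le\delta. \tag{CA}$$

This much weaker condition already closes the scaling gap. Define

$$E(z,r)=\frac1r\operatorname*{ess\,sup}_{t-r^2<s<t}\int_{B_r(x)}|u(\cdot,s)|^2+\frac1r\int_{Q_r(z)}|\nabla u|^2,$$

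$$U(z,r)=\frac1{r^2}\int_{Q_r(z)}|u|^3,\qquad P(z,r)=\frac1{r^2}\int_{Q_r(z)}|p|^{3/2},\qquad Y=U+P .$$

**Theorem 4.** *Assume (CA). There are $\rho,K>0$ such that, for all $0<r\le\rho$,*

$$\int_{B_r(x)}|\omega(\cdot,t)|\le Kr\quad\text{for all }x\in B_\rho\text{ and a.e. }t\in(-\rho^2,0), \tag{1.2}$$

$$E(z,r)+Y(z,r)\le K\quad\text{for all }z\in\overline{Q_\rho}. \tag{1.3}$$

So a singularity is either of Type I, in the sense of (1.3), or it is accompanied by intense vortex arcs whose ratio of chord to length tends to zero. By (1.2), the set $\{|\omega|>\Lambda\}$ fills at most a fraction $CK/(\Lambda r^2)$ of $B_r(x)$. It is therefore sparse at the scale $\Lambda^{-1/2}$ predicted in [G13]. The constant $K$ is not small, so the criterion of [G13] does not apply, and Theorem 1 needs a different argument.

The threshold $M$ is handled by an unconditional estimate.

**Theorem 5.** *For every suitable weak solution in $Q_1$ there is $C$ such that, for all $t\in(-\frac14,0]$ and all $\Lambda\ge1$,*

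$$\int_{B_{1/4}\cap\{|\omega(\cdot,t)|\le\Lambda\}}|\nabla\omega(x,t)|\,dx\le C\Lambda .$$

*The integral is taken over regular points.*

By the coarea formula, the level surfaces of $|\omega|$ have bounded average area *uniformly in time*. Time-averaged area bounds go back to Constantin [Co].

These local results give continuation criteria for the unforced Cauchy problem with $H^1(\mathbb R^3)$ data. Indeed, $u\in L^3$ and $p\in L^{3/2}$ on $\mathbb R^3\times(0,T)$, so (S1) below bounds $u$ near time $T$ for large $|x|$. Blow-up at time $T$ therefore requires a singular point.

We do not know whether $\pi/2$ is optimal, or whether (CA) alone implies regularity. Our hypotheses are uniform in time, so we do not recover the versions of (1.1) in which $C$ is replaced by an unbounded function.

### Method

Theorem 5 bounds the vorticity flux entering the intense region, and (CA) converts this bound into (1.2). The use of flux and regular shells to reach a Type I bound comes from [LRT].

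We then choose a blow-up limit in which, at the final time, all the flux passes through the origin. Under (A), the final vorticity must then vanish on a surface. Unless viscosity produces hairpin-shaped vortex lines at slightly earlier times, the leading coefficient of the vorticity is divergence free on that surface. The resulting conserved flux is incompatible with decay at infinity.

## 2. Standard facts

We use the following results from [CKN, Lin, LS]; see also [ESS, §2]. The constants depend only on bounds for $f$ and its derivatives.

**(S1)** There are $\varepsilon_0,r_0>0$ such that, if $r\le r_0$ and $Y(z,r)\le\varepsilon_0$, then for every $m\ge0$ the spatial derivative $\nabla^mu$ is continuous on $\overline{Q_{r/2}(z)}$ and bounded there by $C_mr^{-1-m}$.

**(S2)** For $r\le1$ and $0<\theta\le\frac12$,
$$E(z,r/2)\le C\big(1+Y(z,r)\big),\qquad P(z,\theta r)\le C\theta P(z,r)+C\theta^{-2}U(z,r).$$

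**(S3)** The singular set, including its part at the final time, has zero one-dimensional parabolic Hausdorff measure.

**(S4)** Consider suitable weak solutions in $Q_R$ with $(E+Y)(0,R)$ bounded and with forces tending uniformly to zero. A subsequence converges in $Q_{R/2}$ to an unforced suitable weak solution. The velocities converge strongly in $L^3$, and the pressures weakly in $L^{3/2}$.

By (S2), $Y(z,r)\to0$ as $r\to0$ at each regular point. By (S1), the regular set is therefore relatively open, and all spatial derivatives of $u$ are continuous on it. There

$$(\partial_t-\Delta)\omega=\omega\cdot\nabla u-u\cdot\nabla\omega+\operatorname{curl}f \tag{2.1}$$

holds classically. By (S3), almost every time slice is free of singular points. Likewise, for almost every $a$ there is no singular point with $|x|=a$.

The *rescaling* of $u$ about $(x,t)$ by the factor $r$ is $ru(x+r\,\cdot,t+r^2\,\cdot)$.

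**Lemma 2.1.** *Let $u_n\to v$ in $L^3(Q_\rho(z))$, where the $u_n$ are suitable weak solutions whose forces are bounded in every $C^m$. Suppose that $P_n(z,r)\le K$ for all $r\le\rho$, and that $z$ is regular for $v$. Then there is $r>0$ such that, for large $n$, each $\nabla^mu_n$ is bounded on $\overline{Q_r(z)}$ uniformly in $n$. The vorticities converge uniformly there, with all spatial derivatives.*

*Proof.* By (S2), $Y_n(z,\theta r)\le C\theta K+C\theta^{-2}U_n(z,r)$. Also $U_n(z,r)\to U_v(z,r)=O(r^3)$. Choose $\theta$ small, then $r$ small, and apply (S1). Equation (2.1) bounds the time derivatives of $\nabla^m\omega_n$, so the Arzelà–Ascoli theorem applies. ∎

## 3. Proof of Theorem 5

We decompose a time slice into cubes on which (S1) applies. The count of cubes is the one behind the box-dimension bound of [RS]. On each cube we use polynomial approximation, in the spirit of [Yo].

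**Counting cubes.** The energy bounds give $u\in L^{10/3}(Q_1)$. Write $p=p_1+p_2$, where $p_1=R_iR_j(\mathbf 1_{B_{3/4}}u_iu_j)$ and the $R_i$ are the Riesz transforms. Then $p_1\in L^{5/3}$, and $p_2$ is harmonic in $B_{3/4}$. Hence

$$\int_{-1}^0\sup_{B_{1/2}}|p_2|^{3/2}\,dt<\infty .$$

Fix $t$. Consider dyadic cubes that meet $B_{1/4}$ and have side $\ell\le\ell_0$, where $\ell_0$ is a small dyadic number independent of $t$. Call such a cube, with center $x$, *good* if $Y((x,t),2\ell)\le\varepsilon_0$. Otherwise call it *bad*.

The contribution of $p_2$ to $Y((x,t),2\ell)$ is $O(\ell)$. So if $\ell_0$ is small, Hölder's inequality gives, for a bad cube,

$$\ell^2\le C\int_{Q_{2\ell}(x,t)}\big(|u|^3+|p_1|^{3/2}\big)\le C\ell^{1/2}\Big(\int_{Q_{2\ell}(x,t)}\big(|u|^{10/3}+|p_1|^{5/3}\big)\Big)^{9/10}.$$

The last integral is therefore at least $\ell^{5/3}/C$. For fixed $\ell$ these cylinders have bounded overlap. Thus there are at most $C\ell^{-5/3}$ bad cubes of side $\ell$, with $C$ independent of $t$.

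Every regular point of $B_{1/4}$ lies in a good cube, and hence in a maximal good cube. A maximal good cube has side $\ell_0$ or has a bad parent. So there are at most $C\ell^{-5/3}$ maximal good cubes of side $\ell$.

**The estimate on one cube.** Let $g$ be a component of $\omega(\cdot,t)$, restricted to a segment that crosses a good cube parallel to a coordinate axis. By (S1), $|g^{(7)}|\le C\ell^{-9}$.

Divide the segment into $\lceil\ell^{-2/7}\rceil$ equal intervals $J$. On each $J$, the Taylor polynomial $T$ of $g$ of degree six satisfies $|g-T|\le C$ and $|g'-T'|\le C/|J|$. Since $T$ has at most six intervals of monotonicity,

$$\int_{J\cap\{|g|\le\Lambda\}}|g'|\le C+\int_{\{|T|\le\Lambda+C\}}|T'|\le C\Lambda .$$

Sum over $J$, integrate over the parallel segments, and sum over components and directions. The cube contributes at most $C\Lambda\ell^{12/7}$ to the integral in the theorem. Since $\frac{12}7-\frac53=\frac1{21}>0$, the sum over all maximal good cubes is at most $C\Lambda$. ∎

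## 4. Flux, and the proof of Theorem 4

The next lemma is an elementary case of the decomposition of solenoidal fields into curves [Sm].

**Lemma 4.1.** *Let $D\subset\mathbb R^3$ be bounded and open, with $\partial D\subset S$, where $S$ is a finite disjoint union of smooth surfaces. Let $b$ be smooth and divergence free near $\overline D\cup S$. Suppose that every arc of $b/|b|$ in $D$ has chord at least $c$ times its length.*

*Then there is a measure $\mu$ on a family of integral curves $\gamma\subset D$ of $b$, with total mass at most $\int_S|b|\,d\mathcal H^2$, such that for every ball $B$ of radius $r$,*

$$\int_{B\cap D}|b|\,dx\le\frac{2r}c\,\mu\{\gamma:\gamma\cap B\ne\emptyset\}. \tag{4.1}$$

*Proof.* Let $\Phi_\sigma$ be the flow of $b$, which preserves volume. Let $I$ be the set of points of $D\cap\{b\ne0\}$ whose backward orbits stay in $D$ forever. Then $I$ has finite volume and $\Phi_{-1}(I)\subset I$. For $x\in I$ and integers $n\ge1$,

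$$|\Phi_{-n}(x)-x|\ge c\cdot\operatorname{length}\big(\Phi_{[-1,0]}(x)\big)>0 .$$

So no point of $I$ is recurrent. By the Poincaré recurrence theorem, $|I|=0$.

Let $S^+$ be the set of $\zeta\in\partial D$ such that $\Phi_\sigma(\zeta)\in D$ for all small $\sigma>0$. For $\zeta\in S^+$, let $T(\zeta)\in(0,\infty]$ be the first exit time, and put $\gamma_\zeta=\Phi_{(0,T(\zeta))}(\zeta)$. The set $S^+$ and the function $T$ are Borel. Since $|I|=0$, these curves cover almost all of $D\cap\{b\neq0\}$.

As $\operatorname{div}b=0$, the map $(\zeta,\sigma)\mapsto\Phi_\sigma(\zeta)$ has Jacobian $|b(\zeta)\cdot n(\zeta)|$, where $n$ is a unit normal to $S$. Put $d\mu=|b\cdot n|\,d\mathcal H^2$ on $S^+$. The area formula gives

$$\int_{B\cap D}|b|\,dx\le\int_{S^+}\operatorname{length}(\gamma_\zeta\cap B)\,d\mu(\zeta).$$

Any two points of $\gamma_\zeta\cap B$ are at most $2r/c$ apart in arclength. This proves (4.1). ∎

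**The flux bound.** Assume (CA). Choose $a<\min(\frac14,\frac{c\delta}2)$ such that $\partial B_a\times[-\frac14,0]$ contains no singular point. Then $\omega$ is bounded on this compact set. Every $M$-intense arc in $B_a$ has length less than $\delta$, because a subarc of length $\delta$ would have chord greater than $2a$.

Let $\mathcal T$ be the set of $t\in(-\frac14,0)$ whose time slices contain no singular point. It has full measure. For $t\in\mathcal T$, Theorem 5 and the coarea formula give

$$\int_M^{2M}\mathcal H^2\big(B_a\cap\{|\omega(\cdot,t)|=\lambda\}\big)\,d\lambda\le CM .$$

By Sard's theorem, there is a regular value $\lambda_t\in(M,2M)$ whose level surface has area at most $C$.

Apply Lemma 4.1 to $b=\omega(\cdot,t)$ and $D=B_a\cap\{|\omega|>\lambda_t\}$, with $S$ the union of $\partial B_a$ and this level surface. We obtain measures $\mu_t$, carried by $M$-intense vortex lines in $B_a$, whose **total masses are bounded independently of $t\in\mathcal T$**. For every ball $B$ of radius $r$,

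$$\int_{B\cap B_a}|\omega(\cdot,t)|\le2M|B\cap B_a|+\frac{2r}c\,\mu_t\{\gamma:\gamma\cap B\ne\emptyset\}\le Cr. \tag{4.2}$$

This proves (1.2).

**The Type I bound.** Put $g=|\omega(\cdot,t)|\mathbf 1_{B_a}$ and $\mathcal Ig=|x|^{-2}*g$. Take $\chi\in C_c^\infty(B_a)$ equal to $1$ on $B_{a/2}$. The field $u-\operatorname{curl}(-\Delta)^{-1}(\chi\omega)$ is harmonic in $B_{a/2}$, and it is bounded in $L^1(B_{a/2})$ uniformly for a.e. $t$. Hence $|u|\le C+C\,\mathcal Ig$ on $B_{a/4}$.

Let $B_r(x)\subset B_{a/4}$, and put $g_1=g\mathbf 1_{B_{2r}(x)}$. Summing (4.2) over dyadic annuli gives $\mathcal I(g-g_1)\le C/r$ on $B_r(x)$. It also gives Hedberg's inequality

$$\mathcal Ig_1\le C\inf_{s>0}\big(s\,\mathcal Mg_1+s^{-1}\big)\le C(\mathcal Mg_1)^{1/2},$$

where $\mathcal M$ is the Hardy–Littlewood maximal operator. Since $\|g_1\|_1\le Cr$, the weak $(1,1)$ inequality yields

$$\|u(\cdot,t)\|_{L^{2,\infty}(B_r(x))}\le Cr^{1/2}.$$

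Set $\rho=a/8$, and let $z\in\overline{Q_\rho}$ and $r\le\rho$. We use the interpolation inequality $\|u\|_3^3\le C\|u\|_{2,\infty}^{3/2}\|u\|_6^{3/2}$, then Hölder's inequality in time, then Sobolev's inequality. This gives

$$U(z,r)\le Cr^{-2}\,r^{3/4}\,r^{1/2}\big(rE(z,r)\big)^{3/4}=CE(z,r)^{3/4}.$$

Combining this at radius $r/2$ with (S2), we get for $\theta\le\frac14$

$$Y(z,\theta r)\le C\theta\,Y(z,r)+C\theta^{-2}\big(1+Y(z,r)\big)^{3/4}.$$

For a fixed small $\theta$, the right side is at most $\frac12Y(z,r)+C$. Iteration bounds $Y$ uniformly in $z$ and $r$, and (S2) then bounds $E$. This proves Theorem 4. ∎

## 5. Ancient solutions with chord-arc vortex lines

Let $\mathcal A=\mathcal A(K,c)$ be the class of unforced suitable weak solutions $v$ on $\mathbb R^3\times(-\infty,0)$ such that:

- $E(z,r)+Y(z,r)\le K$ for all $z\in\mathbb R^3\times(-\infty,0]$ and all $r>0$;
- every vortex arc at a negative time has chord at least $c$ times its length.

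This class is invariant under rescaling about points $(x,0)$. In Sections 5 and 6 we write $\omega=\operatorname{curl}v$. We also write $\Omega=\omega(\cdot,0)$, which is defined on $\mathcal R=\{x:(x,0)\text{ is regular}\}$. The complement of $\mathcal R$ is closed and $\mathcal H^1$-null, so $\mathcal R$ is connected.

**Lemma 5.1.** *Every sequence in $\mathcal A$ has a subsequence that converges, in $L^3(Q_R)$ for every $R$, to an element of $\mathcal A$. The same holds for rescalings about $(0,0)$, by factors $r_n\to0$, of a solution satisfying (CA). In both cases Lemma 2.1 applies at every regular point of the limit.*

*Proof.* The limit exists and satisfies the first condition by (S4), Theorem 4 and lower semicontinuity. The same bounds verify the hypotheses of Lemma 2.1.

Near any vortex arc of the limit, the vorticities converge in $C^1$. So the arc is a limit of vortex arcs of the approximating solutions, and it inherits the chord-arc inequality. In the second case, note that for large $n$ the corresponding arcs of the original solution are $M$-intense and shorter than $\delta$. ∎

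**Lemma 5.2.** *For each $v\in\mathcal A$ there are $\eta>0$ and $R_n\to\infty$ such that, for every $m\ge0$,*

$$|\nabla^mv|\le C_mR_n^{-1-m}\quad\text{on }\big\{\,\big||x|-R_n\big|\le2\eta R_n\big\}\times[-\eta R_n^2,0].$$

*Proof.* By Lemma 5.1, a subsequence of $nv(nx,n^2t)$ converges. By (S3), some sphere centered at the origin consists of regular points of the limit at time $0$. Apply Lemma 2.1 on a finite cover of this sphere, and scale back. ∎

**Lemma 5.3.** *For $v\in\mathcal A$, the field $\Omega$ is real analytic on $\mathcal R$.*

*Proof.* Interior analyticity is classical [Ka]. We include a proof because we need it at the final time. After rescaling, all spatial derivatives of $V=(v,\omega)$ are bounded on $Q_1$. Put

$$a_m=\sup_{0<s<1}\frac{(1-s)^m}{m!}\max_{|\alpha|=m}\|\partial_x^\alpha V\|_{L^\infty(Q_s)}<\infty .$$

For $\mathcal L=\Delta$ or $\mathcal L=\partial_t-\Delta$, the interior gradient estimate reads

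$$\|\nabla G\|_{L^\infty(Q_s)}\le Ch^{-1}\|G\|_{L^\infty(Q_{s+h})}+Ch\|\mathcal LG\|_{L^\infty(Q_{s+h})}.$$

Apply it to the derivatives of order $m$ of $\Delta v=-\operatorname{curl}\omega$ and of (2.1), with $h=\epsilon(1-s)/(m+1)$ and $\epsilon\le\frac12$. The Leibniz rule gives

$$a_{m+1}\le\frac C\epsilon a_m+\frac{C\epsilon}{m+1}\Big(a_{m+1}+\sum_{j=0}^ma_ja_{m+1-j}\Big).$$

Choose $\epsilon$ so small, depending on $a_0$, that the terms containing $a_{m+1}$ can be absorbed. Then

$$a_{m+1}\le C'a_m+\frac{C'}{m+1}\sum_{j=1}^ma_ja_{m+1-j}\qquad(m\ge1).$$

By induction, $a_m\le a_1\big(C'(1+a_1)\big)^{m-1}$ for $m\ge1$. These bounds extend to $t=0$ by continuity. ∎

**Proposition 5.4.** *If $v\in\mathcal A$ and $\Omega=0$ almost everywhere on some ball, then $v=0$.*

*Proof.* By analyticity and connectedness, $\Omega=0$ on $\mathcal R$. Fix $t<0$ whose time slice has no singular point. By Lemma 5.2 and (2.1), $|\omega(\cdot,t)|\le C|t|R_n^{-4}$ on $\partial B_{R_n}$ for large $n$. For any fixed $r$, Lemma 4.1 with $D=B_{R_n}$ gives

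$$\int_{B_r}|\omega(\cdot,t)|\le Cr|t|R_n^{-2}\to0 .$$

So $v(\cdot,t)$ is harmonic for a.e. $t$. The bound $\int_{B_R}|v(\cdot,t)|^2\le KR$ for large $R$ then forces $v=0$. ∎

## 6. A Liouville theorem

**Proposition 6.1.** *Let $v\in\mathcal A$. Suppose that $\mathbb R^3\setminus\{0\}\subset\mathcal R$ and*

$$|x\cdot\Omega(x)|\ge c|x||\Omega(x)|\qquad(x\ne0). \tag{6.1}$$

*Then $v=0$.*

The proof rests on a local lemma. Its use of Hermite polynomials at a multiple zero is familiar from scalar parabolic equations [An].

**Lemma 6.2.** *Let $v\in\mathcal A$. Suppose that $\Omega=d^kw$ on an open subset of $\mathcal R$, where $k\ge1$, $d$ is the signed distance to a smooth surface $\Sigma$, and $w$ is smooth and nowhere zero. Then $w$ is tangent to $\Sigma$, and $\operatorname{div}_\Sigma w=0$.*

*Proof.* Put $n=\nabla d$. The identity $\operatorname{div}\Omega=0$ gives

$$k\,w\cdot n+d\operatorname{div}w=0 .$$

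Hence $w\cdot n=0$ on $\Sigma$. Let $\alpha=n\cdot\partial_nw$ on $\Sigma$. Differentiating the identity along $n$ gives $k\alpha+\operatorname{div}w=0$ on $\Sigma$. Since $\operatorname{div}w=\operatorname{div}_\Sigma w+\alpha$, we obtain

$$\operatorname{div}_\Sigma w=-(k+1)\alpha .$$

We must show that $\alpha=0$.

*Step 1: expansion for negative times.* Fix $y\in\Sigma$, and take Cartesian coordinates $X$ centered at $y$ with $e_3=n(y)$. Write $G\in O_j$ if all spatial derivatives of $G$ are bounded near $(y,0)$ and

$$|\nabla^mG(y,t)|\le C|t|^{(j-m)/2}\qquad\text{for }0\le m<j .$$

For $j\le0$ only boundedness is required. For $j\ge1$, Taylor's theorem gives $|G|\le C(|X|+|t|^{1/2})^j$. We use the following rule.

> If $G\in O_0$, $G(X,0)=O(|X|^j)$ and $(\partial_t-\Delta)G\in O_{j-2}$, then $G\in O_j$.

To prove the rule, integrate $\partial_t\nabla^mG=\Delta\nabla^mG+\nabla^m(\partial_t-\Delta)G$ in time at the point $y$, successively for $m=j-1,j-2,\dots,0$.

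If $\omega\in O_i$, then (2.1) gives $(\partial_t-\Delta)\omega\in O_{i-1}$. Starting from $i=0$, the rule therefore yields $\omega\in O_k$.

Let $H_k(s,t)=e^{t\partial_s^2}s^k$ be the heat polynomial of degree $k$. One more application of the rule gives

$$\omega-H_k(X_3,t)\,w(y)\in O_{k+1}.$$

Since $w_3(y)=0$, we have $\omega_3\in O_{k+1}$. Hence

$$(\partial_t-\Delta)\omega_3=\omega\cdot\nabla v_3-v\cdot\nabla\omega_3\in O_k .$$

At time zero, $\Omega_3=X_3^k\big(\alpha(y)X_3+\beta_1X_1+\beta_2X_2\big)+O(|X|^{k+2})$ for some constants $\beta_1,\beta_2$. The rule now gives

$$\omega_3-\alpha(y)H_{k+1}(X_3,t)-(\beta_1X_1+\beta_2X_2)H_k(X_3,t)\in O_{k+2}.$$

Put $h_k(s)=H_k(s,-1)$. At the point $x=y+\varepsilon s\,n(y)$ and time $t=-\varepsilon^2$, we have shown that

$$\omega=\varepsilon^k\big(h_k(s)w(y)+O(\varepsilon)\big),\qquad\omega\cdot n(y)=\varepsilon^{k+1}\big(\alpha(y)h_{k+1}(s)+O(\varepsilon)\big). \tag{6.2}$$

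The errors are locally uniform in $(y,s)\in\Sigma\times\mathbb R$.

*Step 2: a hairpin.* By (6.2), in the coordinates $(y,s)$ the field $\varepsilon^{-k}\omega(\cdot,-\varepsilon^2)$ converges locally uniformly, as $\varepsilon\to0$, to the smooth system

$$\dot y=h_k(s)\,w(y),\qquad\dot s=\alpha(y)\,h_{k+1}(s). \tag{6.3}$$

Each $h_j$ is a rescaled Hermite polynomial, so it has $j$ simple real zeros. Also $h_{k+1}'=(k+1)h_k$. Thus, if $s_0$ is a zero of $h_k$, then $h_k'(s_0)\ne0$ and $h_{k+1}(s_0)\ne0$.

Suppose that $\alpha(y_0)\ne0$. Let $(y(\sigma),s(\sigma))$ solve (6.3) with initial value $(y_0,s_0)$. Then $y(\sigma)=\Psi_{\tau(\sigma)}(y_0)$, where $\Psi$ is the flow of $w$ on $\Sigma$ and

$$\tau(\sigma)=\int_0^\sigma h_k(s(\sigma'))\,d\sigma' .$$

We have $\tau'(0)=0$ and $\tau''(0)=\alpha(y_0)h_k'(s_0)h_{k+1}(s_0)\ne0$. So there are small $\sigma_-<0<\sigma_+$ with $\tau(\sigma_-)=\tau(\sigma_+)\neq0$. For these values, $y(\sigma_-)=y(\sigma_+)\ne y_0$.

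By Gronwall's inequality, the trajectories of $\varepsilon^{-k}\omega(\cdot,-\varepsilon^2)$ through $(y_0,s_0)$ converge to this solution on $[\sigma_-,\sigma_+]$. For small $\varepsilon$ they are nonconstant, so they trace vortex arcs. In physical space their chords tend to zero, while their lengths are at least $2|y(\sigma_+)-y_0|-o(1)$. This contradicts $v\in\mathcal A$. ∎

**Proof of Proposition 6.1.** Suppose that $v\ne0$. By Proposition 5.4, $\Omega\not\equiv0$.

*Step 1: $\Omega$ vanishes on a surface.* Let $Z$ be the zero set of $\Omega$ in $\mathbb R^3\setminus\{0\}$. By (6.1), it is also the zero set of the nontrivial analytic function $x\cdot\Omega$. In particular, $Z$ has locally finite $\mathcal H^2$ measure in $\mathbb R^3\setminus\{0\}$ [Fe, §3.4].

By Stokes' theorem, $x\cdot\Omega$ has mean zero on every sphere centered at the origin. So it is positive on one ball and negative on another. Every segment that joins these balls and avoids the origin meets $Z$. Thus some orthogonal projection of $Z$ has positive area, and $\mathcal H^2(Z)>0$.

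Let $Z_k\subset Z$ be the set where $\Omega$ vanishes to order exactly $k$. By analyticity, $Z=\bigcup_{k\ge1}Z_k$. Fix $k$ with $\mathcal H^2(Z_k)>0$.

Let $\Sigma\subset Z_k$ be the set of points $x$ near which $\Omega=d^kw$, where $d$ is the signed distance to an analytic surface through $x$, and $w$ is smooth and nowhere zero. Near each of its points $\Sigma$ coincides with that surface, so $\Sigma$ is an embedded surface. We claim:

> $(*)$ Each $x\in Z_k$ has a neighborhood $N$ such that $\mathcal H^2(Z_k\cap N)>0$ implies $x\in\Sigma$.

To see this, choose a component $\varphi$ of $\nabla^{k-1}\Omega$ with $\nabla\varphi(x)\ne0$. Choose $N$ so that $S=N\cap\{\varphi=0\}$ is a connected analytic surface. It contains $Z_k\cap N$. If this subset has positive area, then all derivatives of $\Omega$ of order less than $k$ vanish identically on $S$, by analyticity. Taylor's formula then gives $\Omega=d^kw$ with $w(x)\ne0$. This proves $(*)$.

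By $(*)$ and a countable cover of $Z_k$, the surface $\Sigma$ is nonempty. By $(*)$ again, $\Sigma$ is relatively closed in $Z_k$.

*Step 2: a conserved flux on $\Sigma$.* Dividing (6.1) by $|d|^k$ and using continuity gives $|x\cdot w|\ge c|x||w|$ on $\Sigma$. Locally $w|_\Sigma$ is determined up to sign. So we may define $W=\pm w$ on all of $\Sigma$ by requiring $x\cdot W>0$. By Lemma 6.2, $W$ is a smooth tangent field with $\operatorname{div}_\Sigma W=0$. Moreover,

$$|W|=|\nabla^k\Omega|/k! ,$$

and the right side is locally Lipschitz on $\mathbb R^3\setminus\{0\}$.

Let $\psi\in C_c^\infty(0,\infty)$. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Since $\Sigma$ is closed in $Z_k$, the function $\psi(|x|)\chi(|W|/\varepsilon)$ has compact support in $\Sigma$. Its derivative along $W$ therefore integrates to zero over $\Sigma$.

The term in which the derivative falls on $\chi$ is bounded by

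$$C\,\mathcal H^2\{x\in\Sigma:\ |x|\in\operatorname{supp}\psi,\ 0<|W|\le2\varepsilon\}.$$

This tends to zero with $\varepsilon$, because the area is locally finite. We conclude that

$$\int_\Sigma\psi'(|x|)\,W\cdot\frac x{|x|}\,d\mathcal H^2=0 .$$

So the image of the positive measure $W\cdot\frac{x}{|x|}\,d\mathcal H^2$ under $x\mapsto|x|$ equals $q\,dr$ for a constant $q$. Since $\Sigma\neq\emptyset$, we have $q>0$. With $R_n$ and $\eta$ from Lemma 5.2, put $A_n=\{||x|-R_n|\le\eta R_n\}$. Then

$$2\eta qR_n\le\int_{\Sigma\cap A_n}|W|\,d\mathcal H^2. \tag{6.4}$$

*Step 3: decay of this flux.* Cover $A_n$ by a bounded number of cubes $\mathsf Q$ of side $\ell=\eta R_n/2$, each meeting $A_n$. Lemma 5.2 applies on each of them.

Let $\varphi$ be any component of $\nabla^{k-1}\Omega$. It vanishes on $\Sigma$, so $|\nabla\varphi|=\sum_i|\partial_i\varphi||n_i|$ there, where $n$ is a unit normal. On a segment in $\mathsf Q$ parallel to $e_i$, Rolle's theorem gives a zero of $\partial_i\varphi$ between any two zeros of $\varphi$. Therefore the sum of $|\partial_i\varphi|$ over the zeros of $\varphi$ on that segment is at most $\sup_{\mathsf Q}|\nabla\varphi|+\ell\sup_{\mathsf Q}|\nabla^2\varphi|$.

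The area formula for the three coordinate projections now gives

$$\int_{\Sigma\cap\mathsf Q}|\nabla\varphi|\,d\mathcal H^2\le3\ell^2\Big(\sup_{\mathsf Q}|\nabla\varphi|+\ell\sup_{\mathsf Q}|\nabla^2\varphi|\Big)\le CR_n^{-k}.$$

Summing over components and cubes, the right side of (6.4) is at most $CR_n^{-k}$. As $R_n\to\infty$, this contradicts $q>0$. ∎

## 7. Proofs of Theorems 1 and 3

Assume the hypothesis of either theorem, so that (CA) holds. Suppose that there is a singular point. After translating and rescaling, we may take it to be $(0,0)$. Let $\mathcal T$ and $\mu_t$ be as in Section 4.

### A limit whose final flux passes through the origin

Take times in $\mathcal T$ tending to $0$. The images of $\mu_t$ under $\gamma\mapsto\operatorname{dist}(\gamma,0)$ are measures of bounded mass on $[0,a]$. Along a subsequence they converge weakly to a finite measure $\nu$.

Since $\nu((0,1/j])\to0$ as $j\to\infty$, we can choose $t_j\in\mathcal T$ with $|t_j|\le j^{-5}$ and

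$$\mu_{t_j}\{\gamma:\ j^{-3}\le\operatorname{dist}(\gamma,0)\le j^{-1}\}\to0. \tag{7.1}$$

Rescale $u$ about $(0,0)$ by $r_j=j^{-2}$. By Lemma 5.1, a subsequence converges to some $v\in\mathcal A$. By Lemma 2.1, the origin is singular for $v$. In particular, $v\ne0$.

Let $\Omega$ be the final vorticity of $v$, defined on $\mathcal R$, and put $\omega_j(x)=r_j^2\omega(r_jx,t_j)$. Since $t_j/r_j^2\to0$, Lemma 2.1 shows that $\omega_j\to\Omega$ locally uniformly on $\mathcal R$.

Dilate the curves of $\mu_{t_j}$ by $1/r_j$, keeping their weights. They become vortex lines of $\omega_j$. Call a dilated curve *central* if it meets $B_{1/j}$, and let $m_j$ be the measure restricted to the central curves. The masses of the $m_j$ are bounded.

By (7.1), the noncentral curves that meet a fixed ball have mass tending to zero. Rescaling (4.2) and applying Fatou's lemma, we obtain

$$\int_B|\Omega|\le\frac{2r}c\,\liminf_{j\to\infty}m_j\{\gamma:\gamma\cap B\ne\emptyset\} \tag{7.2}$$

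for every ball $B$ of radius $r$.

### Proof of Theorem 3

Pass to a subsequence with $e(t_j)\to e$. The sign of $\xi\cdot e(t_j)$ is constant along each curve. So any two points $x,x'$ of one curve satisfy

$$|(x-x')\cdot e(t_j)|\ge c|x-x'| .$$

Let $B$ be a small ball centered at a unit vector orthogonal to $e$. Taking $x'\in B_{1/j}$ above, we see that no central curve meets $B$ when $j$ is large. By (7.2), $\Omega=0$ almost everywhere on $B$. Proposition 5.4 gives $v=0$, a contradiction. ∎

### Proof of Theorem 1

Before dilation the curves have length at most $\delta$. So (A) gives $\gamma'(s)\cdot\gamma'(s')\ge c$ for any two points of one curve. Integrating once gives

$$\big|(\gamma(s)-\gamma(s'))\cdot\gamma'(s)\big|\ge c\,|\gamma(s)-\gamma(s')| . \tag{7.3}$$

Integrating twice gives, for $s_1<s_2<s_3$,

$$(\gamma(s_2)-\gamma(s_1))\cdot(\gamma(s_3)-\gamma(s_2))\ge c\,|\gamma(s_2)-\gamma(s_1)|\,|\gamma(s_3)-\gamma(s_2)| . \tag{7.4}$$

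Thus every triangle with vertices on one curve has an angle whose cosine is at most $-c$. We now verify the two hypotheses of Proposition 6.1.

*Inequality (6.1) holds on $\mathcal R\setminus\{0\}$.* Suppose that it fails at a point $x_0$. Then $\Omega(x_0)\neq0$. By locally uniform convergence, there is a ball $B\subset\mathcal R$ around $x_0$ such that, for large $j$,

$$|(x-x')\cdot\omega_j(x)|<c\,|x-x'|\,|\omega_j(x)|\qquad\text{for all }x\in B,\ x'\in B_{1/j}.$$

By (7.3), no central curve meets $B$. Then (7.2) gives $\Omega=0$ on $B$, a contradiction.

*Every $y\ne0$ belongs to $\mathcal R$.* Fix $y\neq0$ and a unit vector $e\perp y$, and put $\eta=c/10$. Along a subsequence, the images of $m_j$ under $\gamma\mapsto\operatorname{dist}(\gamma,y)$ converge weakly to a finite measure $\nu_y$ on $[0,|y|+1]$.

Consider a triangle with one vertex in each of the balls

$$B_{1/j},\qquad B_{\eta\rho}(y),\qquad B_{\eta\rho}(y+\rho e).$$

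If $\rho$ is small and $j$ is large, its angle at the first vertex is acute, and the cosines of the other two angles have modulus at most $c/2$. By (7.4), no curve meets all three balls.

Hence every central curve that meets $B_{\eta\rho}(y+\rho e)$ satisfies $\eta\rho\le\operatorname{dist}(\gamma,y)\le2\rho$. By (7.2),

$$\frac1\rho\int_{B_{\eta\rho}(y+\rho e)}|\Omega|\le\frac{2\eta}c\,\nu_y\big((0,2\rho]\big)\longrightarrow0\qquad\text{as }\rho\to0. \tag{7.5}$$

Rescale $v$ about $(y,0)$ by factors $\rho_n\to0$. A subsequence converges to some $\tilde v\in\mathcal A$. By (7.5), Lemma 2.1 and Fatou's lemma, the final vorticity of $\tilde v$ vanishes almost everywhere on $B_\eta(e)$. Proposition 5.4 gives $\tilde v=0$. Lemma 2.1 then shows that $(y,0)$ is regular for $v$.

Both hypotheses of Proposition 6.1 hold, so $v=0$. This contradicts the singularity of $v$ at the origin, and proves Theorem 1. ∎
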